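\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\def\Z{\mathbb Z}
\def\PP{\mathbb P}
\def\EE{\mathbb E}
\def\B{\mathbf{B}}
\def\one{\mathbf{1}}
\def\uu{\mathbf{u}}
\def\Good{\mathcal{A}}
\def\eps{\varepsilon}
\def\hd{\widehat{\delta}}
\newcommand{\floor}[1]{\lfloor {#1} \rfloor}
\newcommand{\ceil}[1]{\lceil {#1} \rceil}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Sharp Constants for the Fluctuations of Internal DLA}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the inner and outer errors of internal DLA on $\Z^d$ to leading order, together with their exact tail exponents, for every $d\ge2$. When $d\ge 3$, the two errors of a cluster of radius $r$ are asymptotic in probability to different multiples of $\sqrt{\log r}$. When $d=2$, both are asymptotic to $\pi^{-1/2}\log r$. In particular, the known logarithmic bound in the plane is sharp.
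\end{abstract}

Internal diffusion limited aggregation (internal DLA) grows a random set $A(n)\subset\Z^d$ one site at a time, starting from $A(0)=\emptyset$. The $n$th particle performs simple random walk from the origin until it is outside $A(n-1)$, and the site where it stops is adjoined to give $A(n)$. For real $t$ put $A(t)=A(\floor t)$. Write $\B(z,r)=\{x\in\Z^d:|x-z|<r\}$ and $\B_r=\B(0,r)$, and denote the volume of the Euclidean unit ball by $\omega_d$. The {\bf outer} and {\bf inner errors} are
\[
\delta_+(r)=\max_{x\in A(\omega_dr^d)}|x|-r,\qquad
\delta_-(r)=r-\min_{x\notin A(\omega_dr^d)}|x|.
\]
Jerison, Levine and Sheffield \cite{JLS1,JLS2} and Asselah and Gaudilli\`ere \cite{AG1,AG2} showed that both are $O(L)$, where
\[
L=L(r)=\begin{cases}\log r,& d=2,\\ \sqrt{\log r},& d\ge3.\end{cases}
\]
This paper determines the constants.

For $d\ge3$, let $g(0)$ be the expected number of visits of simple random walk to its starting point. For $W\subset \Z^d$, let $p_W(x,y)$ be the probability that a walk from $x$ reaches $y$ with all of its earlier positions in $W$. For a unit vector $\uu$ and $s>0$, define
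\begin{equation}\label{eq:kappa}
\Phi_\uu(s)=\sup_{W,x}\frac{\uu\cdot x+s\log p_W(0,x)}{|W|},
\qquad
\frac1{4\kappa_d}=\sup_{|\uu|=1}\int_0^\infty\Phi_\uu(s)\,ds .
\end{equation}
The first supremum is over finite sets $W\ni0$ and sites $x$ with $p_W(0,x)>0$. Lemma~\ref{lem:kappa} will show that $0<\kappa_d<\frac12\operatorname{arccosh}d<d/g(0)$. Set
\[
\beta_+=\kappa_d,\quad \beta_-=\frac d{g(0)}\quad(d\ge3),
\qquad\qquad \beta_+=\beta_-=\pi\quad(d=2).
\]

\begin{theorem}\label{thm:main}
Fix $d\ge2$, a sign $\pm$, and $a>0$.
\begin{itemize}
\item[\em (a)] If $\beta_\pm a^2\ge d-1$, then $\PP\{\delta_\pm(r)>aL\}=r^{d-1-\beta_\pm a^2+o(1)}$.
\item[\em (b)] If $\beta_\pm a^2<d-1$, then $\PP\{\delta_\pm(r)\le aL\}=O(r^{-\gamma})$ for every $\gamma$.
\item[\em (c)] The ratio $\delta_\pm(r)/L$ tends to $\sqrt{(d-1)/\beta_\pm}$ in probability. Almost surely,
\[
\liminf_{r\to\infty}\frac{\delta_\pm(r)}L=\sqrt{\frac{d-1}{\beta_\pm}},
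\qquad
\limsup_{r\to\infty}\frac{\delta_\pm(r)}L=\sqrt{\frac{d}{\beta_\pm}}.
\]
\end{itemize}
\end{theorem}

Since $\beta_+\le\beta_-$, parts (a) and (b) identify the best constant $a(\gamma,d)$ in the main theorems of \cite{JLS2} and \cite{JLS1}.

\begin{corollary}
Let $d\ge2$ and $\gamma>0$, and put $a_*=\sqrt{(d-1+\gamma)/\beta_+}$. The inequality
\[
\PP\bigl(\{\B_{r-aL}\subset A(\omega_dr^d)\subset\B_{r+aL}\}^c\bigr)\le r^{-\gamma}
\]
holds for all large $r$ if $a>a_*$, and fails for all large $r$ if $a<a_*$.
\end{corollary}

The three constants come from three mechanisms. For $d\ge3$, a site at depth $\ell$ should have been visited by about $d\ell^2/g(0)$ particles, and the inner error is produced by a site that all of them happen to miss. The outer error is produced by a thin tentacle, and $e^{-\kappa_dm^2}$ is roughly the probability of the cheapest tentacle of length $m$. Widening a tentacle takes more particles but eases the passage of later ones, and \eqref{eq:kappa} balances these effects. A straight row of sites is not optimal, and we have no closed form for $\kappa_d$. Because $\kappa_d<d/g(0)$, the outer error typically exceeds the inner error by a constant factor. In the plane, holes and tentacles are both negligible. There the boundary follows a logarithmically correlated field, whose extremes give both errors.

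Section~\ref{sec:main} reduces Theorem~\ref{thm:main} to two main lemmas, an upper bound and a lower bound. Section~\ref{sec:green} collects estimates on harmonic functions, and Section~\ref{sec:tentacle} studies the variational problem \eqref{eq:kappa}. The main lemmas are proved in Section~\ref{sec:high} for $d\ge3$ and in Section~\ref{sec:plane} for $d=2$.

\subsection*{Earlier work on the size of the fluctuations}

The spherical limit shape is due to Lawler, Bramson and Griffeath \cite{LBG}, and Lawler \cite{Law} bounded the errors by $r^{1/3}$ times a power of $\log r$. The $O(L)$ bounds of \cite{JLS1,JLS2,AG1,AG2} date from 2010. Averaged fluctuations converge to a variant of the Gaussian free field \cite{JLS3}.

The closest earlier work on lower bounds is by Asselah and Gaudilli\`ere \cite{AG3}. For $d\ge3$ they proved that $\delta_-(r)\ge c\sqrt{\log r}$ infinitely often, for a small unspecified $c$, so the order in \cite{JLS2} is optimal. For $d=2$ they obtained a lower bound of order $\sqrt{\log r\log\log r}$, infinitely often, for the larger of the two errors, and they conjectured that both errors reach order $\log r$. Sharpness in the plane was also predicted in \cite{JLS1,JLS2}, and it is recorded as open in the April 2026 paper \cite{BSY}.

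We use two earlier results on internal DLA: the $O(L)$ bound and, for $d=2$, the thin tentacle estimate of \cite{JLS1}. Testing the cluster against a discrete Poisson kernel is the method of \cite{JLS1,JLS2}. Forcing a Poisson wave of particles to build a tentacle is an idea from \cite{AG3}, where a tapered tentacle is also proposed in the plane. Other borrowed ideas are credited where they appear.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

The radius $r$ is always large. Positive constants $c,C$ may depend on $d$ and on fixed parameters such as $a$, and $f\asymp f'$ means $cf'\le f\le Cf'$. An event holds {\bf with overwhelming probability} (w.o.p.) if it fails with probability $O(r^{-\gamma})$ for every $\gamma$. All such bounds below are uniform in the sites and radii involved, so we may intersect polynomially many of these events.

It is convenient to release the particles at random times. Let $N$ be an independent Poisson process of rate one, and put
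\[
A_s=A(N(\omega_ds^d)).
\]
Define $\hd_\pm(r)$ as we defined $\delta_\pm(r)$, with $A_r$ in place of $A(\omega_dr^d)$. In the next two lemmas, $d\ge2$, the sign and $a>0$ are fixed.

\begin{lemma}\label{lem:upper} {\em (Upper bound)}
$\PP\{\hd_\pm(r)>aL\}\le r^{d-1-\beta_\pm a^2+o(1)}$.
\end{lemma}

\begin{lemma}\label{lem:lower} {\em (Lower bound)}
The event $\{\hd_\pm(r)>aL\}$
\begin{itemize}
\item[\em (a)] has probability at least $r^{d-1-\beta_\pm a^2-o(1)}$, if $\beta_\pm a^2\ge d-1$;
\item[\em (b)] holds w.o.p., if $\beta_\pm a^2<d-1$;
\item[\em (c)] almost surely holds for an unbounded set of $r$, if $\beta_\pm a^2<d$.
\end{itemize}
\end{lemma}

We deduce Theorem~\ref{thm:main}. By the Poisson tail bound,
\begin{equation}\label{eq:depoisson}
A_{r-L^{3/4}}\subset A(\omega_dr^d)\subset A_{r+L^{3/4}}
\end{equation}
except with probability $C\exp(-cr^{d-2}L^{3/2})$, hence w.o.p. By Borel--Cantelli, \eqref{eq:depoisson} almost surely holds for all large integers $r$. The clusters increase with $r$, and $L^{3/4}=o(L)$. Applying the two lemmas with values of $a$ arbitrarily close to the given one, we see that they also hold for $\delta_\pm$.

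This proves (a), (b) and the convergence in probability. The latter gives almost sure convergence along a subsequence, and hence the upper bound on the $\liminf$. Lemma~\ref{lem:lower}(c) gives the lower bound on the $\limsup$. The two remaining bounds follow along the integers from Borel--Cantelli, using (b) when $\beta_\pm a^2<d-1$ and (a) when $\beta_\pm a^2>d$. They extend to real $r$ because $r\pm\delta_\pm(r)$ is nondecreasing. \qed

\medskip
The proofs of the lemmas start from the following known result, proved in \cite[Section~2]{JLS1} for $d=2$ and in \cite[Section~1]{JLS2} for $d\ge3$, where it is phrased as the absence of early and late points. For each $\gamma$ there is a $C$ such that, with probability at least $1-r^{-\gamma}$, we have $\B_{s-CL}\subset A(\omega_ds^d)\subset\B_{s+CL}$ for all $s\le r$. For the rest of the paper set
\[
k=L\log L,\qquad
\Good=\{\B_{s-k}\subset A_s\subset\B_{s+k}\text{ for all }0\le s\le3r\}.
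\]
Since $k^2/\log r\to\infty$, the Poisson tail bound shows that w.o.p.\ $(N(\omega_ds^d)/\omega_d)^{1/d}$ is within $k/2$ of $s$ for all $s\le3r$. Hence $\Good$ holds w.o.p.

\section{Green function estimates}\label{sec:green}

Let $X$ be simple random walk, $\tau_R$ its exit time from $\B_R$, and $\partial U$ the outer vertex boundary of $U$. Let $\Delta f(x)=\frac1{2d}\sum_{y\sim x}(f(y)-f(x))$. For $d\ge3$ let $g$ be the Green function of $\Z^d$. For $d=2$ let $g$ be a suitable constant minus the potential kernel. Then $\Delta g=-\one_{\{0\}}$ and \cite[Theorems 4.3.1 and 4.4.4]{LL}
\begin{equation}\label{eq:g}
g(x)=\Gamma(|x|)+O(|x|^{-d}),\qquad
\Gamma(s)=\begin{cases}-\frac2\pi\log s,&d=2,\\[2pt] \frac{2}{(d-2)\omega_d}s^{2-d},&d\ge3.\end{cases}
\end{equation}
In both cases $\Gamma'(s)=-2s^{1-d}/\omega_d$. Write $G_U$ for the Green function of the walk killed on leaving $U$, extended by zero, and put $G_R=G_{\B_R}$. The function $G_R(\cdot,y)$ is subharmonic on all of $\Z^d\setminus\{y\}$. From $G_R(0,y)=g(y)-\EE_yg(X_{\tau_R})$ we get
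\begin{equation}\label{eq:G0}
G_R(0,y)=\frac{2}{\omega_d}R^{1-d}\bigl(R-|y|+O(1)\bigr),\qquad 0<R-|y|\le\sqrt R.
\end{equation}
In particular, $\PP_0\{X_{\tau_R}=w\}\le CR^{1-d}$ for every $w$.

The comparison function in the next proof is the one used for the divisible sandpile in \cite{LP}.

\begin{lemma}\label{lem:odometer}
If $y\in\B_R$, and both $|y|$ and $R$ are within $r^{1/3}$ of $r$, then
\[
\omega_dr^dG_R(0,y)-\sum_xG_R(x,y)=d(r-|y|)^2-d(r-R)^2+O(1+|r-R|).
\]
\end{lemma}

\begin{proof}
Let $v(x)=\omega_dr^d(g(x)-\Gamma(r))+|x|^2-r^2$. Since $\Delta v=1-\omega_dr^d\one_{\{0\}}$, the left side equals $v(y)-\EE_yv(X_{\tau_R})$. By \eqref{eq:g} and Taylor's theorem, $v(x)=d(|x|-r)^2+O(1)$ whenever $\bigl||x|-r\bigr|\le2r^{1/3}$.
\end{proof}

Next we construct a discrete Poisson kernel. For $d=2$ it is a variant of the function $H_\zeta$ of \cite{JLS1}. Part (c) below is a version of an estimate in \cite[Section~2]{JLS2}.

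\begin{lemma}\label{lem:kernel}
There is a constant $C_0$, and for each $\zeta\in\Z^d\setminus\{0\}$ a function $f_\zeta$ harmonic on $\{x:|x-\zeta|>1\}$, such that the following hold.
\begin{itemize}
\item[\em (a)] For $x\neq\zeta$,
\[
f_\zeta(x)=\frac{|\zeta|^2-|x|^2}{d\omega_d|\zeta|\,|x-\zeta|^d}+O(|x-\zeta|^{-d}).
\]
In particular, $f_\zeta(x)\asymp(|\zeta|-|x|)/|x-\zeta|^d$ when $|x|\le|\zeta|-C_0$.
\item[\em (b)] If $|\zeta|$ and $r+t$ are within $r^{1/3}$ of $r$, and $r+t\le|\zeta|-C_0-1$, then
\[
\sum_{x\in\B_{r+t}}f_\zeta(x)-\omega_dr^df_\zeta(0)=t+O(1).
\]
\item[\em (c)] Let $d\ge3$, $r/2\le R\le3r$ and $0<R-|y|\le3k$. Then
\[
G_R(x,y)\le \frac{Ck(R+k-|x|)}{|x-y|^d}\qquad\text{for }x\in\B_R,\ |x-y|\ge k,
\]
and $\sum_xG_R(x,y)^2\le Ck$.
\end{itemize}
\end{lemma}

\begin{proof}
With $e_1,\dots,e_d$ the standard basis, put
\[
f_\zeta(x)=\frac1{d|\zeta|}\sum_{j=1}^d\zeta_j\bigl(g(x-\zeta+e_j)-g(x-\zeta)\bigr)-\frac{\chi(x)}{|\zeta|},
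\]
where $\chi=\frac1{2\pi}$ if $d=2$ and $\chi(x)=\frac{d-2}{2d}g(x-\zeta)$ if $d\ge3$. Part (a) follows from \eqref{eq:g} and the identity $|\zeta|^2-|x|^2=2\zeta\cdot(\zeta-x)-|x-\zeta|^2$.

For (b), let $\rho=r+t$. For $x\in\B_\rho$ we have $f_\zeta(x)=\frac1{2d}\sum G_\rho(x,y)f_\zeta(w)$, summed over adjacent pairs $y\in\B_\rho$, $w\in\partial\B_\rho$. Lemma~\ref{lem:odometer}, with both radii equal to $\rho$, gives
\[
\Bigl|\sum_{\B_\rho}f_\zeta-\omega_d\rho^df_\zeta(0)\Bigr|\le C\sum_{\partial\B_\rho}f_\zeta\le C.
\]
The last step uses (a) and the fact that $\partial\B_\rho$ has $O(D^{d-1})$ points within distance $D$ of $\zeta$. Finally, $\omega_d(\rho^d-r^d)f_\zeta(0)=t+O(1)$ by (a).

For (c), let $\zeta$ be a lattice point nearest to $(R+k)y/|y|$. The inequality $G_R(x,y)\le Ckf_\zeta(x)$ holds on $\partial\B_R$. It also holds for $x\in\B_R$ with $k-1\le|x-y|<k$, since there $g(x-y)\le Ck^{2-d}$. By the maximum principle it holds on $\B_R\setminus\B(y,k)$, and (a) gives the first bound. Thus $G_R(x,y)\le Ck|x-y|^{1-d}$ outside $\B(y,k)$. Using $G_R(x,y)\le g(x-y)$ inside this ball, we obtain the second bound.
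\end{proof}

The following crossing estimate is essentially \cite[Lemma~1.6]{AG2}. We include a proof of the form we need. A walk {\bf crosses $U$ in $W$} if all its positions before its exit time from $U$ lie in $W$.

\begin{lemma}\label{lem:cross}
If $m,n\ge1$ and $|W\cap\B_m|\le n$, then a walk from $0$ crosses $\B_m$ in $W$ with probability at most $C\exp\bigl(-c(m^d/n)^{1/(d-1)}\bigr)$.
\end{lemma}

\begin{proof}
Crossing is impossible unless $n\ge m$. Let $w=C_1(n/m)^{1/(d-1)}$ for a large constant $C_1$. We may assume $m\ge8w$, since otherwise the bound is trivial. Then $\B_m$ contains at least $m/8w$ disjoint concentric annuli of width $4w$. At least half of them contain at most $16nw/m=16C_1^{1-d}w^d$ points of $W$.

When the walk first passes the middle sphere of such an annulus, run it for $t=\floor{w^2/4}$ steps. By Doob's inequality, it moves distance $w$ with probability at most $1/4$. It ends at a point of $W$ in the annulus with probability at most $Ct^{-d/2}C_1^{1-d}w^d\le1/4$. So with conditional probability at least $1/2$, it leaves $W$ before leaving the annulus. The crossing probability is therefore at most $2^{-m/16w}$.
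\end{proof}

For a function $F$ on $\Z^d$, define
\[
M(F)=\sum_{x\in A_r}F(x)-\omega_dr^dF(0).
\]
The next lemma is a multiplicative form of the martingale argument of \cite{JLS1}. It is also close to the way the method of \cite{LBG} is sharpened in \cite{AG1,AG2}.

\begin{lemma}\label{lem:exp}
Let $U\ni0$ be finite. Suppose that $\Delta F\le0$ and $F>-1$ on $U$, and that $F\ge-1$ on $\partial U$. Then for every $t$,
\[
\PP\{M(F)\ge t,\ A_r\subset U\}\le\exp\Bigl(-t+\sum_{U}\bigl(F-\log(1+F)\bigr)\Bigr).
\]
\end{lemma}

\begin{proof}
Let $\Pi_n=\one\{A(n)\subset U\}\prod_{x\in A(n)}(1+F(x))$. Optional stopping for the next walk gives $\EE\Pi_{n+1}\le(1+F(0))\EE\Pi_n$. Averaging over the Poisson number $N=N(\omega_dr^d)$, we get $\EE\Pi_N\le\exp(\omega_dr^dF(0))$. Since $F-\log(1+F)\ge0$, on the event in question
\[
\log\Pi_N\ge\omega_dr^dF(0)+t-\sum_U\bigl(F-\log(1+F)\bigr).
\]
Now apply Markov's inequality.
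\end{proof}

We will often use that $F-\log(1+F)\le F^2$ when $F\ge-1/2$.

\section{The cost of a tentacle}\label{sec:tentacle}

In this section $d\ge3$, and all sets are deterministic.

\begin{lemma}\label{lem:kappa}
Each $\Phi_\uu$ is nonincreasing, and $0\le\Phi_\uu(s)\le C(1+s)^{1-d}$. Moreover $0<\kappa_d<\frac12\operatorname{arccosh}d<d/g(0)$.
\end{lemma}

\begin{proof}
Monotonicity is clear, and taking $x=0$ shows $\Phi_\uu\ge0$. If $p_W(0,x)>0$ then $|x|\le|W|$, so $\Phi_\uu\le1$. For $x\ne0$ we have $p_W(0,x)\le g(x)/g(0)\le1-1/g(0)$. Together with Lemma~\ref{lem:cross}, this gives
\[
-\log p_W(0,x)\ge c|x|\,(|x|/|W|)^{1/(d-1)}.
\]
So the ratio in \eqref{eq:kappa}, which is at most $|x|/|W|$, can be positive only if $|x|/|W|\le(cs)^{1-d}$. This proves the bound on $\Phi_\uu$. As $d\ge3$, it follows that $\kappa_d>0$.

Let $\theta=\operatorname{arccosh}d$. For $W=\{0,e_1,\dots,(j-1)e_1\}$ we have $p_W(0,je_1)=\sinh\theta/\sinh((j+1)\theta)$. Letting $j\to\infty$ gives $\Phi_{e_1}(s)\ge1-s\theta$. As $W\uparrow\Z^d$, on the other hand, $p_W(0,je_1)$ tends to $g(je_1)/g(0)$, which decays only polynomially in $j$. Hence $\Phi_{e_1}(s)>0$ for all $s$. Thus $\int\Phi_{e_1}>1/(2\theta)$ and $\kappa_d<\theta/2$. The last inequality follows from $\theta<d$ and the classical bound $g(0)<2$.
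\end{proof}

\begin{lemma}\label{lem:build} {\em (A cheap tentacle)}
For each $\eps>0$ there are a unit vector $\uu$ and a constant $C_\eps$ with the following property. For all large $m$ there are distinct sites $x_1=0,x_2,\dots,x_n$ such that $n\le C_\eps m$, $\max_i\uu\cdot x_i\ge m$, and
\[
\prod_{i=2}^np_{\{x_1,\dots,x_{i-1}\}}(0,x_i)\ge e^{-(\kappa_d+\eps)m^2}.
\]
\end{lemma}

\begin{proof}
Approximate the integral in \eqref{eq:kappa} by a Riemann sum. We find $\uu$, a mesh $\sigma>0$, and pairs $(W_j,z_j)$ for $1\le j\le J$ such that, with $c_j=-\log p_{W_j}(0,z_j)$,
\[
I:=\sigma\sum_{j=1}^J\frac{\uu\cdot z_j-j\sigma c_j}{|W_j|}>\frac1{4(\kappa_d+\eps)}
\]
and every term is nonnegative. We may replace $W_j$ by its connected component containing $0$. Put $\alpha=\sigma^2\sum_jjc_j/|W_j|$. Implied constants in this proof depend on these choices.

For large $\mu$, form a chain of translates consisting of $\floor{\sigma\mu/|W_j|}$ copies of each $W_j$, in the order $j=J,J-1,\dots,1$. The first copy has base point $0$, and the copy that follows $y+W_j$ has base point $y+z_j$. The last base point has $\uu$-coordinate $(\alpha+I)\mu+O(1)$. This is at least $m$ for a suitable $\mu=m/(\alpha+I)+O(1)$.

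List the sites copy by copy, omitting repetitions, and list each copy in order of graph distance from its base point. There are at most $J\sigma\mu$ sites. A walk can reach $x_i$ through earlier sites by passing from base point to base point through the earlier copies, and then following a path of bounded length. At most $j\sigma\mu$ sites are listed after any given copy of $W_j$. So minus the logarithm of the product is at most
\[
\sum_j\frac{\sigma\mu}{|W_j|}\,c_j\,j\sigma\mu+O(\mu)
=\frac{\alpha m^2}{(\alpha+I)^2}+O(m)\le\frac{m^2}{4I}+O(m).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:cost} {\em (No tentacle is cheaper)}
Fix $\alpha>0$. Let $0\in V\subset\B_m$ with $|V|\le m^{2-\alpha}$, and let $q(x)$ be the probability that a walk from $x$ crosses $\B_m$ in $V$. Then, uniformly in $V$ as $m\to\infty$,
\[
\prod_{x\in V}q(x)\le e^{-(\kappa_d-o(1))m^2}.
\]
\end{lemma}

\begin{proof}
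The function $q$ is harmonic on $V$. It equals $0$ on $\B_m\setminus V$ and $1$ outside $\B_m$. We may assume $q>0$ on $V$. Put $\varphi=-\log q$, and number the sites of $V$ as $x_1,x_2,\dots$ so that $\varphi(x_i)$ is nonincreasing. We will cut $V$ along level sets of $\varphi$ and use each piece as a competitor in \eqref{eq:kappa}.

Let $b=\ceil{\log^2m}$ and $\mu=2\kappa_dm$. Give $x_i$ the weight $(1+i/\mu)^{1-d}$, so that the total weight is at most $C\mu$. By averaging, we can choose $t_0\in\varphi(0)+\{0,\dots,b-1\}$ such that, with $t_j=t_0-jb$, the sites where $\varphi\in\bigcup_j(t_j,t_j+1]$ have total weight at most $C\mu/b$. Let
\[
S_j=\{x\in V:t_{j+1}<\varphi(x)\le t_j+1\},\qquad N_j=|\{x\in V:\varphi(x)>t_{j+1}\}|.
\]
Each site lies in at most two of the sets $S_j$, and the sites lying in two have total weight at most $C\mu/b$.

Set $y_0=0$. Suppose that $y_j\in V$ satisfies $t_{j+1}<\varphi(y_j)\le t_j$, and run a walk from $y_j$ until it leaves $S_j$. Call $y\in\partial S_j$ \emph{low} if $y\notin\B_m$, or if $y\in V$ and $\varphi(y)\le t_{j+1}$. Every other $y\in\partial S_j$ has $q(y)\le e^{-t_j-1}$. A low point $y$ has a neighbor $x\in S_j$, so $q(y)\le2d\,q(x)<2de^{-t_{j+1}}$. Since $q(y_j)\ge e^{-t_j}$, optional stopping shows that the exit point is low with probability at least $e^{-b}/4d$. There are at most $2d|V|$ exit points, so some low point $y_{j+1}$ satisfies
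\[
c_j:=-\log p_{S_j}(y_j,y_{j+1})\le b+C\log m=(1+o(1))b.
\]
If $y_{j+1}\in V$, then $t_{j+2}<\varphi(y_{j+1})\le t_{j+1}$ and we continue. Since $\varphi\ge0$, the procedure ends at some $y_J\notin\B_m$, and $t_j\ge0$ for all $j<J$.

Take $\uu=y_J/|y_J|$. If $x_i\in S_j$ then $i\le N_j$. By the definition and monotonicity of $\Phi_\uu$,
\[
\uu\cdot(y_{j+1}-y_j)-\frac{c_jN_j}\mu\le|S_j|\,\Phi_\uu(N_j/\mu)\le\sum_{i:\,x_i\in S_j}\Phi_\uu(i/\mu).
\]
Sum over $j<J$, using Lemma~\ref{lem:kappa} for the sites that are counted twice:
\[
m-\frac1\mu\sum_{j<J}c_jN_j\le\mu\int_0^\infty\Phi_\uu+\frac{C\mu}b\le\frac m2+o(m).
\]
Thus $\sum_{j<J}c_jN_j\ge(\kappa_d-o(1))m^2$. A site $x$ is counted by $N_j$, for $j<J$, only if $0\le t_j<\varphi(x)+b$. This happens for at most $\varphi(x)/b+2$ values of $j$. Hence
\[
\sum_{j<J}c_jN_j\le(1+o(1))\Bigl(\sum_{x\in V}\varphi(x)+2b|V|\Bigr).
\]
The lemma follows because $b|V|=o(m^2)$.
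\end{proof}

\section{Proofs of main lemmas for $d\ge3$}\label{sec:high}

Here $L^2=\log r$. Put $\eta=1/(20d)$ and $h=L^{1-\eta}$. We first show that, as seen by a random walk, the cluster is a ball up to an error $O(h)$. Call the set $A_s$ {\bf regular} if the following hold for an independent walk.
\begin{itemize}
\item[(R1)] A walk from $0$ crosses $\B_{s-h}$ in $A_s$ with probability at least $1-(\log L)^{-1/2}$.
\item[(R2)] If $|x|\ge s+h$, then a walk from $x$ crosses $\B(x,h)$ in $A_s$ with probability at most $\exp(-L^\eta)$.
\end{itemize}

\begin{lemma}\label{lem:regular}
Uniformly in $s\in[r/2,r]$, the set $A_s$ is regular w.o.p.
\end{lemma}

\begin{proof}
We write the proof for $s=r$. Other values of $s$ require only a change of notation. Let $\ell=L^{7/8}$, and call the points of $\mathcal H=\B_{r-\ell}\setminus A_r$ holes. On $\Good$, all holes lie outside $\B_{r-k}$.

Fix a set $Y\subset\B_{r-\ell}\setminus\B_{r-k}$ with $\ceil L$ points, and let
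\[
F=-c_0L^{-2/3}\sum_{y\in Y}G_r(\cdot,y).
\]
Since $\sum_{y\in Y}g(x-y)\le C|Y|^{2/d}$, we have $F\ge-1/2$ if $c_0$ is small. Lemma~\ref{lem:odometer} gives $M(F)\ge cL^{1/3}\ell^2=cL^{25/12}$ for every possible $A_r$. Lemma~\ref{lem:kernel}(c) gives $\sum F^2\le CL^{2/3}k$. By Lemma~\ref{lem:exp} with $U=\B_{r+k}\setminus Y$,
\[
\PP(\Good\cap\{Y\subset\mathcal H\})\le\exp(-cL^{25/12}).
\]
Only $e^{O(L^2)}$ such sets $Y$ have diameter at most $2k$. So w.o.p.
\begin{equation}\label{eq:fewholes}
\text{every ball of radius $k$ contains at most $L$ holes.}
\end{equation}
Assume $\Good$ and \eqref{eq:fewholes}. Then $|\mathcal H|\le CL(r/k)^{d-1}$, and \eqref{eq:G0} gives
\[
\sum_{y\in\mathcal H}G_r(0,y)\le CLk^{2-d}\le C/\log L.
\]
Since $h\ge\ell$, this proves (R1).

For (R2) we may assume $r+h\le|x|<r+k$. Let $\zeta$ be a lattice point nearest to $(r+3k)x/|x|$. Then $\sum_{\B_{r+k}}f_\zeta^2\le C/k$. Lemma~\ref{lem:exp}, with $F=L^{3/2}f_\zeta$ and $U=\B_{r+k}$, gives
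\[
\PP(\Good\cap\{M(f_\zeta)\ge\ell\})\le\exp(-L^{19/8}+CL^2).
\]
So we may also assume $M(f_\zeta)\le\ell$. By \eqref{eq:fewholes}, there are at most $CL(D/k)^{d-1}$ holes within distance $D\ge k$ of $\zeta$. Summing over dyadic $D$ yields $\sum_{\mathcal H}f_\zeta\le CLk^{1-d}\le C$. Now by Lemma~\ref{lem:kernel}(b),
\[
\sum_{A_r\setminus\B_{r-\ell}}f_\zeta=M(f_\zeta)+\ell+\sum_{\mathcal H}f_\zeta+O(1)\le3\ell.
\]
The terms on the left are positive, and $f_\zeta\ge ck^{1-d}$ on $\B(x,h)$. Therefore $|A_r\cap\B(x,h)|\le Ck^{d-1}\ell\le L^{d-1/9}$. Since $h^d/L^{d-1/9}\ge L^{1/20}$, Lemma~\ref{lem:cross} gives (R2).
\end{proof}

We will also use a second construction of the process, analogous to Sellke's construction of an epidemic \cite{Sel}. In the time variable $\omega_ds^d$, the cluster is a Markov chain that adds a vacant site $x$ at rate $p_{A_s}(0,x)$. Attach to the sites independent exponential {\bf clocks} $\xi_x$ of mean one, and add $x$ at the first $t$ for which
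\[
\Lambda_x(t)=\int_0^t\one\{x\notin A_s\}\,p_{A_s}(0,x)\;d\,\omega_d\,s^{d-1}\,\mathrm ds
\]
reaches $\xi_x$. By the lack of memory of the exponential law, this produces the same chain. In this construction,
\begin{equation}\label{eq:clock}
x\in A_r\quad\text{if and only if}\quad\xi_x\le\Lambda_x(r).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:upper} for $d\ge3$]
On $\Good$, only the $r^{d-1+o(1)}$ sites of $\B_{r+k}\setminus\B_{r-k}$ can produce an error. So it suffices to bound the probability for each such site by $r^{-\beta_\pm a^2+o(1)}$.

\emph{Inner error.} Let $aL<r-|y|\le k$. Take $F=-G_r(\cdot,y)/g(0)$ and $U=\B_{r+k}\setminus\{y\}$. Then $F(y)\ge-1$, and $F\ge-1+1/g(0)$ elsewhere. Hence $\sum_U(F-\log(1+F))\le C\sum F^2\le Ck$. Lemma~\ref{lem:odometer} gives $M(F)\ge\beta_-a^2L^2-C$ for every possible $A_r$. By Lemma~\ref{lem:exp},
\[
\PP(\Good\cap\{y\notin A_r\})\le\exp(-\beta_-a^2L^2+Ck)=r^{-\beta_-a^2+o(1)}.
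\]

\emph{Outer error.} Use the clocks, and work on the event that $\Good$ holds and $A_r$ is regular. Suppose $x\in A_r$ lies in a ball $D$ disjoint from $\B_r$. Let $q_D(x)$ be the probability that a walk from $x$ crosses $D$ in $A_r$. We claim that
\begin{equation}\label{eq:smallclock}
\xi_x\le Ck^2q_D(x).
\end{equation}
Indeed, the integrand defining $\Lambda_x(r)$ vanishes for $s<r-k-1$. For the remaining $s$ we have $p_{A_s}(0,x)\le G_{A_r}(0,x)=G_{A_r}(x,0)$. To reach $0$, a walk from $x$ must first leave $D$, at a point $w$ with $|w|\ge r-1$. There $G_{A_r}(w,0)\le G_{r+k}(w,0)\le Ckr^{1-d}$ by \eqref{eq:G0}. So $G_{A_r}(x,0)\le Ckr^{1-d}q_D(x)$, and \eqref{eq:clock} gives the claim.

Fix $z$ with $r+aL<|z|<r+k$. Let $m=aL-h$ and $V=A_r\cap\B(z,m)$. By \eqref{eq:smallclock} with $D=\B(x,h)$, and by (R2), each $x\in V$ has $\xi_x\le Ck^2\exp(-L^\eta)$. Put $n=\ceil{L^{2-\eta/2}}$. The probability that $\B(z,m)$ contains $n$ clocks this small is at most
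\[
\bigl(Ck^{d+2}\exp(-L^\eta)\bigr)^n\le\exp(-cL^{2+\eta/2}).
\]
So w.o.p.\ $|V|\le n$.

Now apply \eqref{eq:smallclock} with $D=\B(z,m)$, for which $q_D$ is determined by $V$. Fix a set $V_0$ with $z\in V_0\subset D$ and $|V_0|\le n$. The event $V=V_0$ forces $\xi_x\le Ck^2q(x)$ for all $x\in V_0$, where $q(x)$ is the probability of crossing $D$ in $V_0$ from $x$. By independence of the clocks and Lemma~\ref{lem:cost}, this has probability at most $(Ck^2)^ne^{-(\kappa_d-o(1))m^2}$. There are at most $(Ck^d)^n$ choices of $V_0$, and $n\log k=o(L^2)$. Hence $\PP\{z\in A_r\}\le r^{-\kappa_da^2+o(1)}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lower} for $d\ge3$]
\emph{Inner error.} Use the clocks, and let
\[
Y_r=\{y\in\Z^d:aL<r-|y|\le aL+1\},
\]
so that $|Y_r|\ge cr^{d-1}$. W.o.p., $\Good$ holds and $A_t$ is regular for every $t\in(r+\Z)\cap[r/2,r]$. We claim that on this event
\begin{equation}\label{eq:hazard}
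\Lambda_y(r)\le(\beta_-a^2+o(1))\log r\qquad\text{for all }y\in Y_r.
\end{equation}

The integrand vanishes for $s<|y|-k-1$. For larger $s\le r$, choose $t\in r+\Z$ with $s\le t<s+1$, and let $R=\max(t,|y|)+2h$. Distinguishing whether the walk reaches $y$ before or after it leaves $\B_R$, we get
\[
p_{A_s}(0,y)\le\frac{G_R(0,y)}{G_R(y,y)}+Cr^{1-d}\sum_{w\in\partial\B_R}p_{A_t}(w,y).
\]
A walk from $w$ must cross $\B(w,h)$ before reaching $y$. So (R2) and Lemma~\ref{lem:kernel}(c) give
\[
p_{A_t}(w,y)\le e^{-L^\eta}\max_{w'\in\partial\B(w,h)}G_{r+k}(w',y)\le\frac{Ce^{-L^\eta}k^d}{(k+|w-y|)^d}.
\]
The sum over $w$ is therefore at most $Ck^{d-1}e^{-L^\eta}=o(1)$. Also $G_R(y,y)\ge G_{2h}(0,0)=g(0)-o(1)$. By \eqref{eq:G0},
\[
\Lambda_y(r)\le\frac{2d+o(1)}{g(0)}\int_{|y|-k-1}^r\bigl((s-|y|)_++Ch\bigr)\,ds.
\]
This proves \eqref{eq:hazard}, since $hk=o(L^2)$.

Fix $\eps>0$, and let $E_r$ be the event that $\xi_y>(\beta_-a^2+\eps)\log r$ for some $y\in Y_r$. By \eqref{eq:clock} and \eqref{eq:hazard}, w.o.p.\ $E_r$ implies $\hd_-(r)>aL$. By independence,
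\[
\PP(E_r)\ge1-\exp(-cr^{d-1-\beta_-a^2-\eps}).
\]
Since $\eps$ is arbitrary, (a) and (b) follow. For large even integers $r$ the sets $Y_r$ are disjoint, so the events $E_r$ are independent. If $\beta_-a^2+\eps<d$, their probabilities have infinite sum. The two Borel--Cantelli lemmas now give (c).

\emph{Outer error.} Return to the construction by walks. Fix $0<\eps<1$, and take $\uu$ and $x_1,\dots,x_n$ from Lemma~\ref{lem:build} with $m=(a+\eps)L/(1-\eps)$. Condition on $(A_s)_{s\le r-1}$, and suppose $A_{r-1}$ is regular. Let $R=r-1-h$. Say that a walk has \emph{type} $w$ if it crosses $\B_R$ in $A_{r-1}$ and exits at $w$.

By the invariance principle, a walk exits $\B_R$ through the cap $\{w:|w/|w|-\uu|\le\eps/C_\eps\}$ with probability bounded below. Each exit point has probability at most $Cr^{1-d}$. So by (R1), for some $c_\eps>0$ the cap contains at least $c_\eps r^{d-1}$ points $w$ such that type $w$ has probability at least $c_\eps r^{1-d}$. Among the walks released between $r-1$ and $r$, the numbers of walks of these types are independent Poisson variables, with means bounded above and below. Their continuations after time $\tau_R$ are independent walks.

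Call such a $w$ \emph{successful} if there are at least $n$ walks of type $w$ and, for each $i\le n$, the $i$th of them goes on from $w$ to $w+x_i$ through $w+\{x_1,\dots,x_{i-1}\}$. These events are independent. Each has probability at least
\[
e^{-O(n\log n)}e^{-(\kappa_d+\eps)m^2}=r^{-b-o(1)},\qquad b=\frac{(\kappa_d+\eps)(a+\eps)^2}{(1-\eps)^2}.
\]
If $w$ is successful, then by induction $w+x_i$ is occupied once the $i$th walk of type $w$ has settled, whatever the other walks do. Since $|x_i|\le n\le C_\eps m$, some $i$ satisfies
\[
|w+x_i|\ge|w|+x_i\cdot w/|w|\ge R+(1-\eps)m>r+aL.
\]
Thus, whenever $A_{r-1}$ is regular,
\[
\PP\{\hd_+(r)>aL\mid(A_s)_{s\le r-1}\}\ge1-\exp(-r^{d-1-b-o(1)}).
\]
As $\eps\to0$ we have $b\to\kappa_da^2$, which proves (a) and (b). Almost surely $A_{r-1}$ is regular for all large integers $r$. So if $b<d$, the conditional probabilities have infinite sum, and L\'evy's extension of the Borel--Cantelli lemma gives (c).
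\end{proof}

\section{Proofs of main lemmas for $d=2$}\label{sec:plane}

Now $L=\log r$. The constant $\pi$ comes from the estimate
\begin{equation}\label{eq:variance}
\sum_{x\in\B_{|\zeta|-u}}f_\zeta(x)^2=\frac1{2\pi}\log\frac{|\zeta|}u+O(1),\qquad k\le u\le|\zeta|.
\end{equation}
To prove it, replace $f_\zeta$ by the main term in Lemma~\ref{lem:kernel}(a), and the sum by an integral. The total error is $O(\sum_{x\neq\zeta}|x-\zeta|^{-3})=O(1)$. On the circle of radius $t|\zeta|$, the square of the main term has mean $(2\pi|\zeta|)^{-2}(1+t^2)/(1-t^2)$. Integrating in polar coordinates gives \eqref{eq:variance}.

We need the thin tentacle estimate \cite[Lemma~A]{JLS1}: there are constants $b_0,c,C>0$ such that for all $n$, all $m\ge2$ and all $|x|\ge m$,
\begin{equation}\label{eq:thin}
\PP\{x\in A(n),\ |A(n)\cap\B(x,m)|\le b_0m^2\}\le Ce^{-cm^2/\log m}.
\end{equation}
The next lemma says that a single harmonic sum locates the boundary near $\zeta$ to within $o(L)$.

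\begin{lemma}\label{lem:flat}
W.o.p., the following holds for all $\zeta\in\Z^2$ with $\bigl||\zeta|-r-3k\bigr|\le1$ and all $x\in\B(\zeta,5k)$. If $|x|<r+M(f_\zeta)-L^{3/4}$, then $x\in A_r$. If $|x|>r+M(f_\zeta)+L^{9/10}$, then $x\notin A_r$.
\end{lemma}

\begin{proof}
Fix $\zeta$ and write $H=M(f_\zeta)$. On $\Good$ we have $|H|\le k+C$, by Lemma~\ref{lem:kernel}(b). Fix a site $y$ with $|y-\zeta|\le L^3$ and $\bigl||y|-r\bigr|\le k$. Put
\[
\ell=\sqrt L,\qquad R=|y|+\ell,\qquad\psi=\frac{G_R(\cdot,y)}{4\ell},\qquad U=\B_{r+k}\setminus\{y\}.
\]
We first show that
\begin{equation}\label{eq:cancel}
\max\psi\le\frac{C\log L}{\ell},\qquad\sum_U(f_\zeta-\psi)^2\le C\log L.
\end{equation}

Let $y^*=R^2y/|y|^2$. The Green function of the continuum disk is
\[
\bar G(x)=\frac2\pi\log\frac{|y|\,|x-y^*|}{R\,|x-y|}=\frac1\pi\log(1+Q),
\qquad Q=\frac{(R^2-|x|^2)(R^2-|y|^2)}{R^2|x-y|^2}.
\]
Write $y^*=\sum_i\theta_iy_i$ as a convex combination of the corners of a lattice square, and let
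\[
\widetilde G(x)=g(x-y)-\sum_i\theta_ig(x-y_i)+\frac2\pi\log\frac{|y|}R .
\]
By \eqref{eq:g}, $\widetilde G=\bar G+O(|x-y|^{-2})$ on $\B_R\cup\partial\B_R$. On $\partial\B_R$ this gives $|\widetilde G|\le C\ell|x-y|^{-2}\le Cf_{y_1}$. The difference $G_R(\cdot,y)-\widetilde G$ is harmonic in $\B_R$, so its absolute value is at most $Cf_{y_1}$ there too. Hence
\begin{equation}\label{eq:disk}
G_R(x,y)=\frac1\pi\log(1+Q)+O(|x-y|^{-1}),\qquad x\in\B_R\setminus\{y\}.
\end{equation}
Note that $1+Q\le(1+2\ell/|x-y|)^2$. This gives the first bound in \eqref{eq:cancel}, since $G_R(y,y)$ exceeds the average of the neighboring values by $1$. It also gives $\psi(x)\le C/|x-y|$. As $f_\zeta(x)\le C/|x-\zeta|$, the sites with $|x-y|\le L^4$ contribute $O(\log L)$ to the sum in \eqref{eq:cancel}. For the other $x\in U\cap\B_R$, \eqref{eq:disk} and Lemma~\ref{lem:kernel}(a) give
\[
\psi(x)=\frac{R^2-|x|^2}{2\pi R|x-y|^2}+O\Bigl(\frac1{\ell|x-y|}\Bigr)=f_\zeta(x)+O\Bigl(\frac1{\ell|x-y|}\Bigr).
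\]
For the other $x\in U\setminus\B_R$ the same comparison holds, because $\psi(x)=0$ and $f_\zeta(x)\le Ck|x-y|^{-2}$. So these sites contribute $O(L/\ell^2)=O(1)$, which proves \eqref{eq:cancel}.

By Lemma~\ref{lem:odometer}, $M(-\psi)\ge r-|y|-Ck/\ell$ for every possible $A_r$. So $|y|<r+H-L^{3/4}$ implies $M(f_\zeta-\psi)\ge\frac12L^{3/4}$. Apply Lemma~\ref{lem:exp} to $F=L^{2/5}(f_\zeta-\psi)$, which is superharmonic on $U$ and at least $-1/2$ on $U\cup\partial U$. We obtain
\[
\PP\bigl(\Good\cap\{y\notin A_r,\ |y|<r+H-L^{3/4}\}\bigr)\le\exp\bigl(-\tfrac12L^{23/20}+CL^{4/5}\log L\bigr).
\]
Thus w.o.p.\ $A_r$ contains every site of $\B':=\B_{r+H-L^{3/4}}$ within distance $L^3$ of $\zeta$. This proves the first assertion.

On this event and $\Good$, we have $\sum_{\B'\setminus A_r}f_\zeta\le Ck^2/L^3$. Lemma~\ref{lem:kernel}(b) then gives $\sum_{A_r\setminus\B'}f_\zeta=L^{3/4}+O(1)$. Since $f_\zeta\ge c/k$ on $A_r\cap\B(\zeta,6k)$, at most $CkL^{3/4}$ sites of $A_r\setminus\B'$ lie in $\B(\zeta,6k)$. Put $m=L^{9/10}$. A site $x$ violating the second assertion would have $x\in A_r$ and $|A_r\cap\B(x,m)|\le CkL^{3/4}\le b_0m^2$. By \eqref{eq:thin}, w.o.p.\ there is no such site.
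\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:upper} for $d=2$]
By $\Good$ and Lemma~\ref{lem:flat}, w.o.p.\ the event $\hd_\pm(r)>aL$ implies $\pm M(f_\zeta)\ge aL-L^{9/10}$ for one of the $O(r)$ points $\zeta$ in that lemma. Take $F=\pm2\pi af_\zeta$ and $U=\B_{r+k}$. Since $|F|\le C/k$ on $U\cup\partial U$, \eqref{eq:variance} gives $\sum_U(F-\log(1+F))=(\pi a^2+o(1))L$. By Lemma~\ref{lem:exp}, each $\zeta$ contributes probability at most
\[
\exp\bigl((-2\pi a^2+\pi a^2+o(1))L\bigr)=r^{-\pi a^2+o(1)}.\qedhere
\]
\end{proof}

For the lower bound, we replace $M(f_\zeta)$ by a sum over a Poisson process. Let $s_i$ be the value of $s$ at which the $i$th walk is released, and let $w_i$ be its exit point from $\B_{s_i-k}$ (so $w_i=0$ if $s_i\le k$). Then $s_i-k\le|w_i|\le s_i$, and the pairs $(s_i,w_i)$ form a Poisson process with intensity
\[
\nu(ds,w)=2\pi s\,\PP_0\{X_{\tau_{s-k}}=w\}\,ds.
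\]
Each site $w$ with $|w|\ge k$ has total mass at most $C$, and the remaining sites together have mass $O(k^2)$. For a function $F(s,w)$, put
\[
I(F)=\sum_iF(s_i,w_i)-\int F\,d\nu .
\]
Norms and inner products below are those of $L^2(\nu)$. Since $\log\EE e^{I(F)}=\int(e^F-1-F)\,d\nu$,
\begin{equation}\label{eq:laplace}
\EE e^{I(F)}=(1+o(1))\,e^{\|F\|^2/2}\qquad\text{if }\sup|F|=O(L^{-4})\text{ and }\|F\|^2=O(L).
\end{equation}
Let $K=L^4$, $\rho_\zeta=|\zeta|-K$ and $\mathcal T=\{\zeta\in\Z^2:r-1\le\rho_\zeta\le2r\}$. Define
\[
F_\zeta^u(s,w)=f_\zeta(w)\one\{s\le|\zeta|-u\}.
\]

\begin{lemma}\label{lem:poisson}
Uniformly in $\zeta\in\mathcal T$:
\begin{itemize}
\item[\em (a)] w.o.p., $\hd_\pm(\rho_\zeta)\ge\pm I(F_\zeta^K)-2\sqrt L$;
\item[\em (b)] $\|F_\zeta^u\|^2=\frac1{2\pi}\log(r/u)+O(1)$ for $K\le u\le r$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $f=f_\zeta$ and $\rho=\rho_\zeta$. For $s\le\rho+k$, the function $\sigma(s)=\EE_0f(X_{\tau_s})^2$ is nondecreasing, and $\sigma(s)\le Cf(0)/K\le C/(Kr)$. Hence
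\begin{equation}\label{eq:telescope}
\int_0^\rho\bigl(\sigma(s+k)-\sigma(s-k)\bigr)2\pi s\,ds\le Ck/K.
\end{equation}
Let $T_i$ be the settling time of the $i$th walk, and let $x_i$ be its position at time $\max(\tau_{s_i-k},\min(T_i,\tau_{s_i+k}))$. On $\Good$, for $s_i\le\rho$, this is the site where it settles. Given the release times and the earlier walks, $D_i=f(x_i)-f(w_i)$ has mean zero and variance at most $\sigma(s_i+k)-\sigma(s_i-k)$. Also $|D_i|\le C/K$. Use $e^t\le1+t+t^2$ for $|t|\le1$, and then average over the release times. By \eqref{eq:telescope},
\[
\EE\exp\Bigl(\pm L\sum_{s_i\le\rho}D_i\Bigr)\le\exp(CL^2k/K)\le2.
\]
So w.o.p.\ $I(F_\zeta^K)$ is within $\sqrt L$ of $\sum_{A_\rho}f-\pi\rho^2f(0)$. On $\Good$, the latter quantity lies between $-\hd_-(\rho)-C$ and $\hd_+(\rho)+C$, by the positivity of $f$ and Lemma~\ref{lem:kernel}(b). This proves (a).

For (b), note that $\|F_\zeta^u\|^2=\int_0^{|\zeta|-u}\sigma(s-k)2\pi s\,ds$. By optional stopping and \eqref{eq:telescope}, this differs by $o(1)$ from the expectation of $\sum_{s_i\le|\zeta|-u}f(x_i)^2$. On $\Good$ this sum equals $\frac1{2\pi}\log(r/u)+O(1)$, by \eqref{eq:variance}. It never exceeds the number of walks, so by Cauchy--Schwarz $\Good^c$ contributes $o(1)$ to its expectation.
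\end{proof}

What remains is a truncated second moment argument of the kind used for the planar Gaussian free field \cite{BDG}. We use exponential weights, as in \cite{Ber}.

\begin{proof}[Proof of Lemma~\ref{lem:lower} for $d=2$]
Fix $b>a$ and a small $\eps>0$. The constants $c,C$ will not depend on $\eps$. Let $R=r^{1-\eps}$ and $\mathcal U=\{K,2K,4K,\dots\}\cap[K,R]$. For $\zeta\in\mathcal T$ and $u\in\mathcal U$ put
\[
\phi_\zeta^u=\pm2\pi b\,F_\zeta^u\,\one\{|w-\zeta|\le R\},\qquad
\phi_\zeta=\phi_\zeta^K,\qquad
\chi_\zeta=F_\zeta^K\,\one\{|w-\zeta|>R\}.
\]
Since $f_\zeta(w)\le C/|w-\zeta|$, we have $\|\chi_\zeta\|^2\le C\eps L$. Also, $|w-\zeta|\le R$ forces $s\ge|\zeta|-R$. So Lemma~\ref{lem:poisson}(b) gives
\begin{equation}\label{eq:norms}
\|\phi_\zeta^u\|^2\le2\pi b^2\log(R/u)+C,\qquad\|\phi_\zeta\|^2\ge(2\pi b^2-C\eps)L.
\end{equation}
By \eqref{eq:laplace}, applied to $\eps^{-1/2}\chi_\zeta$ and to its negative,
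\begin{equation}\label{eq:far}
\PP\Bigl\{\max_{\zeta\in\mathcal T}|I(\chi_\zeta)|>\eps^{1/4}L\Bigr\}\le r^{C-\eps^{-1/4}}.
\end{equation}
Define the event
\[
E_\zeta=\bigl\{\,\bigl|I(\phi_\zeta^u)-\|\phi_\zeta^u\|^2\bigr|\le L^{3/4}\text{ for all }u\in\mathcal U\bigr\}.
\]
Combine \eqref{eq:norms}, \eqref{eq:far} and Lemma~\ref{lem:poisson}(a). Outside an event of probability $2r^{C-\eps^{-1/4}}$, for every $\zeta\in\mathcal T$,
\begin{equation}\label{eq:implies}
E_\zeta\quad\text{implies}\quad\hd_\pm(\rho_\zeta)\ge(b-C\eps^{1/4})L.
\end{equation}

We now estimate the chance that some $E_\zeta$ occurs. Let $Z_\zeta=\exp(I(\phi_\zeta)-\frac12\|\phi_\zeta\|^2)$. Since $\langle\phi_\zeta,\phi_\zeta^u\rangle=\|\phi_\zeta^u\|^2$, for $|\theta|=L^{-1/2}$ equation \eqref{eq:laplace} gives
\[
\EE\bigl[Z_\zeta\exp\bigl(\theta(I(\phi_\zeta^u)-\|\phi_\zeta^u\|^2)\bigr)\bigr]=(1+o(1))e^{\theta^2\|\phi_\zeta^u\|^2/2}\le C.
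\]
Hence $\EE[Z_\zeta;E_\zeta^c]\le CL\exp(-L^{1/4})$, and $\EE[Z_\zeta;E_\zeta]=1+o(1)$.

Next suppose $|\zeta-\zeta'|\le R$. Let $u$ be the largest element of $\mathcal U$ not exceeding $\max(K,|\zeta-\zeta'|)$, and let $\phi'=\phi_\zeta-\phi_\zeta^u$. The functions $\phi'$ and $\phi_\zeta^u$ have disjoint supports. So on $E_\zeta$,
\[
Z_\zeta\le\exp\bigl(\tfrac12\|\phi_\zeta^u\|^2+L^{3/4}\bigr)\exp\bigl(I(\phi')-\tfrac12\|\phi'\|^2\bigr).
\]
If $u=K$, then $\phi'=0$. Otherwise $u\le|\zeta-\zeta'|<2u$, and $|\zeta|-|w|\le2u$ on the support of $\phi'$. In that case Lemma~\ref{lem:kernel}(a) gives
\[
\langle\phi',\phi_{\zeta'}\rangle\le C\sum_{w\ne\zeta,\zeta'}\frac{\min(u,|w-\zeta|)}{|w-\zeta|^2\,|w-\zeta'|}\le C.
\]
In both cases, \eqref{eq:laplace} and \eqref{eq:norms} yield
\begin{equation}\label{eq:pair}
\EE[Z_\zeta Z_{\zeta'};E_\zeta]\le r^{o(1)}(R/u)^{\pi b^2}.
\end{equation}

Let $\mathcal T_1=\{\zeta\in\mathcal T:0\le\pm(r-\rho_\zeta)\le1\}$ and $\mathcal T_2=\mathcal T$. For $j=1,2$, a ball of radius $2u$ contains at most $Cu^j$ points of $\mathcal T_j$. Moreover, $\mathcal T_j$ has at least $cr^\eps$ subsets $T$, at mutual distances greater than $2R$, each of diameter at most $R$ and with $|T|\ge cR^j$. For one such set, let $Z=\sum_{\zeta\in T}Z_\zeta\one_{E_\zeta}$. Then $\EE Z=(1+o(1))|T|$, and by \eqref{eq:pair},
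\[
\EE Z^2\le r^{o(1)}|T|\sum_{u\in\mathcal U}u^j(R/u)^{\pi b^2}\le|T|^2\,r^{(\pi b^2-j)_++o(1)}.
\]
By Cauchy--Schwarz, $\PP\{Z>0\}\ge r^{-(\pi b^2-j)_+-o(1)}$. Different sets $T$ depend on disjoint parts of the Poisson process. Therefore
\begin{equation}\label{eq:exists}
\PP\Bigl(\bigcup_{\zeta\in\mathcal T_j}E_\zeta\Bigr)\ge1-\exp\bigl(-r^{\eps-(\pi b^2-j)_+-o(1)}\bigr).
\end{equation}

We finish by combining \eqref{eq:implies} and \eqref{eq:exists}. Given $\gamma$, take $\eps$ so small that $b-C\eps^{1/4}>a$ and the exceptional probability in \eqref{eq:implies} is at most $r^{-\gamma}$. For $\zeta\in\mathcal T_1$, monotonicity of the cluster gives $\hd_\pm(r)\ge\hd_\pm(\rho_\zeta)-1$. Part (a) follows from the case $j=1$, by taking $\gamma>\pi b^2$ and then letting $b\downarrow a$. Part (b) follows from the case $j=1$ with $\pi b^2<1$, since $\gamma$ is arbitrary. For (c), take $j=2$ and $\pi b^2<2$. Then with probability tending to one, $\hd_\pm(\rho)>aL(\rho)$ for some $\rho\in[r-1,2r]$. Hence the set of such $\rho$ is almost surely unbounded.
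\end{proof}

\end{document}
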